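\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\P{{\bf P}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\O{{\cal O}}
\def\G{{\cal G}}
\def\A{{\cal A}}
\def\F{{\cal F}}
\def\g{{\mathfrak g}}
\def\e{\epsilon}
\def\td{{\rm td}}
\def\ch{{\rm ch}}
\newcommand{\st}[2]{\par\medskip{\bf #1} {\it #2}\par\medskip}
\def\pf{{\it Proof}. }
\def\eop{$\Box$\par\medskip}

\begin{document}

\begin{center}
{\Large \bf The hard Lefschetz theorem at a prime for}\\
{\Large \bf irreducible symplectic manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{abstract}
Let $X$ be an irreducible symplectic manifold of dimension $2n$ with
$b_2\geq 5$. Let $p>2n$ be a prime which does not divide the Fujiki
constant, and modulo which the Beauville--Bogomolov form has rank at
least 3. We prove that every class $h$ with $p\nmid\int h^{2n}$
satisfies the hard Lefschetz theorem on $H^*(X,\Z_{(p)})$ modulo
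torsion. We also prove that the derived monodromy group of $X$ is
arithmetic. Both results come from playing two Lagrangian fibrations
over projective space against each other.
\end{abstract}

\medskip
2020MSC: 14J42, 14F08

\section{Introduction}

An {\it irreducible symplectic manifold} is a simply connected compact
K\"ahler manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a
symplectic form. We write $\dim X=2n$ and assume $n\geq 2$. The group
$H^2(X,\Z)$ carries the primitive integral quadratic form $q$ of
Beauville and Bogomolov, and $\int x^{2n}=c\,q(x)^n$ for a positive
rational number $c$, the {\it Fujiki constant}. Hwang [Hw] proved that
a smooth base of a fibration of a projective $X$ is $\P_n$. This line
of research has recently led to the following statement.

\st{Theorem 1.1}{Let $X$ be a projective irreducible symplectic
manifold with $b_2\geq5$ and let $\ell$ be a primitive nef class with
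$q(\ell)=0$. Then $\ell=f^*\O(1)$ for a flat Lagrangian fibration
$f:X\to\P_n$. There are no multiple fibers in codimension one, and
$R^if_*\O_X\cong\Omega^i_{\P_n}$.}

The existence of $f$ is proved in [EM] and [OA1]. The smoothness of
the base is proved in [OA2], and again in [Li] combined with [Xu]. The
other assertions are in [KOS], [KV], [Ma1] and [Ma2]. Several of these
sources are preprints of 2026.

\medskip
One would like to know what these fibrations say about the integral
topology of $X$. Over $\Q$, the cohomology is governed by $H^2$: by
[LL] and [Ve2], the Lefschetz operators and their duals generate a Lie
algebra $\g\cong{\mathfrak{so}}(\widetilde H)$, where $\widetilde H$ is
the sum of $H^2(X,\Q)$ and a hyperbolic plane. The dual operators are
constructed by Hodge theory, which gives no information on their
denominators. We will show that $H^2$ governs these as well.

Call a prime $p$ {\it good} for $X$ if $p>2n$, $c$ is a $p$-adic unit,
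and $q$ modulo $p$ has rank at least 3. Write
$H^i_{(p)}=H^i(X,\Z_{(p)})/\mbox{torsion}$.

\st{Theorem 1.2}{Let $X$ be an irreducible symplectic manifold with
$b_2\geq5$ and let $p$ be a good prime. If $h\in H^2(X,\Z)$ and
$p\nmid\int h^{2n}$, then the dual Lefschetz operator of $h$ preserves
$H^*_{(p)}$, and
$$h^j:H^{2n-j}_{(p)}\longrightarrow H^{2n+j}_{(p)}$$
is bijective for every $j$. In particular, $q$ is unimodular at $p$.}

For the known deformation types every $p>2n$ is good. No odd prime
$p<2n$ can be added for them, because it divides $\int h^{2n}$ for all
$h$. The last sentence of Theorem 1.2 restricts the lattices of
deformation types which are not known.

The {\it derived monodromy group}
${\rm DMon}(X)\subset{\rm GL}(H^*(X,\Q))$ of Taelman [Ta] consists of
the composites of parallel transports and of derived equivalences
between projective deformations of $X$. It preserves the lattice of
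Mukai vectors of topological $K$-theory. Let ${\bf G}$ be the connected
algebraic subgroup of ${\rm GL}(H^*(X,\Q))$ with Lie algebra $\g$, and
let ${\bf G}(\Z)$ be the stabilizer of this lattice.

\st{Theorem 1.3}{If $b_2(X)\geq5$, then ${\rm DMon}(X)$ contains a
subgroup of finite index in ${\bf G}(\Z)$.}

The closest earlier results are those of Taelman [Ta] and Beckmann
[Be1] on the derived monodromy of manifolds of $K3^{[n]}$-type. They
start from a K3 surface, which is not available to us.

\medskip
We deform $X$ to a manifold $M$ with two Lagrangian fibrations and
compose Fourier--Mukai transforms along them. Transverse fibrations
were used in this way, for known deformation types, in [KK] and [HS].
As in [Mk2], the composite turns cup products into dual Lefschetz
operators. The point for Theorem 1.2 is that the rank of its kernel
can be made prime to $p$.

Most of the work goes into extending a kernel of prescribed rank over
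singular fibers about which almost nothing is known (cf.\ [Ar] and
[Ba] for compactified Jacobians). We do this by comparison with vector
bundles obtained by quantization in positive characteristic. Their
construction adapts the method of Bezrukavnikov and Kaledin ([BK],
see also [BV]) to quantum tori. They resemble the rigid bundles of
O'Grady [OG].

Our results have two limitations. They say nothing about the torsion
of the cohomology. They also do not reach the manifolds with
$b_2\leq4$, if such exist.

\medskip
Section 2 constructs Azumaya algebras, and Section 3 turns them into
vector bundles on $M$. Section 4 collects results on sheaves on
Lagrangian fibrations. The kernel is constructed in Section 5, and the
two theorems are proved in Section 6.

For a vector bundle $E$ of rank $r$ we put
$$\mu(E)=c_1(E)/r,\qquad \kappa(E)=\ch(E)e^{-\mu(E)},\qquad
v(E)=\ch(E)\sqrt{\td}.$$
The class $\kappa$ is also defined for Azumaya algebras. For
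$\gamma=\sum\gamma_i$ with $\gamma_i\in H^{2i}$, put
$\gamma(t)=\sum t^i\gamma_i$ and $\gamma^\vee=\gamma(-1)$. We use
freely Fujiki's theorem that $\int\gamma e^x$ is a polynomial in $q(x)$
when $\gamma$ is a polynomial in the Chern classes of $X$. In Sections
2--5 the letter $p$ denotes large auxiliary primes, and the prime of
Theorem 1.2 is called $p_0$.

\section{Results on Azumaya algebras}

\st{Proposition 2.1}{Fix a deformation class of irreducible symplectic
manifolds and an integer $N>0$. For infinitely many primes
$p\equiv1\bmod N$, some projective member of the class carries an
Azumaya algebra $\A$ of degree $p^n$ which is a division algebra at the
generic point and satisfies
$$\kappa(\A)\sqrt{\td}=p^n\sqrt{\td}(1/p).$$}

Take a projective member, embedded by the complete linear system of a
line bundle $L$. Polarized deformations are unobstructed, so the
Hilbert scheme is smooth there. We may thus assume that our member is
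defined over a number field $F\subset\C$ containing the $N$-th roots of
unity. Over a localization of the integers of $F$, it defines a section
of a smooth open subscheme ${\cal H}$ of the Hilbert scheme, all of
whose complex points belong to the given deformation class.

\st{Lemma 2.2}{For infinitely many primes of $F$ of degree one,
Frobenius acts bijectively on $H^2(\O)$ of the reduction.}

\pf This is the argument of [BZ]. Fix a prime $\lambda>2b_2$ and
enlarge $F$ so that its Galois group acts trivially on
$H^2(\Z_\lambda(1))/\lambda$. At a large prime of degree one, the trace
$a$ of Frobenius on $H^2$ is an integer with $|a|\leq b_2p$ and
$a\equiv b_2p\bmod\lambda$. Computed in crystalline cohomology, it is
congruent modulo $p$ to the trace on $H^2(\O)$. If the latter vanishes,
then $a=b_2p$. If this happened at almost all primes of degree one,
then $H^2(\Q_\lambda(1))$ would have trivial semisimplification by
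Chebotarev's theorem. This contradicts its Hodge--Tate
decomposition. \eop

In the rest of this section, $X$ denotes the reduction at a large
prime of this kind, over $k=\overline{\bf F}_p$. It is simply connected
and has the same Hodge numbers as in characteristic zero. It carries a
symplectic form $\sigma$, with Poisson bracket $\{\,,\}$, and
$H^1(L)=0$. The $n$-th power of a generator of $H^2(\O_X)$ is nonzero.
The contraction of $c_1(L)^2$ with $\sigma^{-1}$ is nonzero in
$H^2(\O_X)$, because $q(L)\neq0$.

Let $X\to X'$ be the relative Frobenius, so that
$\O_{X'}\subset\O_X$ and $X'\cong X$. Lemma 2.2 and $H^3(\O)=0$ give
$$H^2(\O_X/\O_{X'})=0.\eqno(2.1)$$
Frobenius is also nonzero on $H^{2n}(\O)$. By duality, the Cartier
operator does not kill $\sigma^n$, hence does not kill $\sigma$. We
scale $\sigma$ so that it is fixed by the Cartier operator.

Let $R=W(k)[\zeta]$ for a primitive $p$-th root of unity $\zeta$, and
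put $\e=\zeta-1$. Thus $p$ is a unit multiple of $\e^{p-1}$. Let $S$ be
the $R$-algebra with generators $x_1,\ldots,x_{2n}$ and relations
$$x_i^p=1,\qquad x_ix_{n+i}=\zeta x_{n+i}x_i\quad(1\leq i\leq n),$$
where the first relation is imposed on all generators and all other
pairs commute. Then $S[1/p]$ is a matrix algebra of degree $p^n$. The
bracket $(ab-ba)/\e$ makes $S_k=\O(\mu_p^{2n})$ a Poisson algebra, with
symplectic form $\sigma_0=\sum d\log x_i\wedge d\log x_{n+i}$.

Let $G_0$ be the group scheme of Poisson automorphisms of $S_k$, and
let $H\subset G_0$ be the stabilizer of the origin. Let $\G$ be the
closure of ${\rm Aut}(S[1/p])$ in ${\rm GL}(S)$. It is flat over $R$,
and $\G_k\subset G_0$. Finally, let $\iota$ be the anti-automorphism of
$S$ which fixes $W(k)$ and the $x_i$ and inverts $\zeta$. It is the
identity modulo $\e$.

\st{Lemma 2.3}{$H$ is smooth and $\G_k$ is a union of connected
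components of $G_0$. Modulo $\e^2$, the group scheme $\G$ is the
trivial deformation of $\G_k$.}

\pf Poisson derivations correspond to closed 1-forms. Decomposing by
characters of $\mu_p^{2n}$, we see that they are the derivations
$$\{a,\cdot\}+\sum c_ix_i\partial_i,\qquad a\in S_k/k,\quad c_i\in k.
\eqno(2.2)$$
Those vanishing at the origin form a space of dimension
$p^{2n}-1=\dim\G_k$. As a scheme, $G_0=\mu_p^{2n}\times H$. Hence $H$
is smooth of this dimension, and $\G_k$ contains its identity
component. Since $\G$ also contains $\mu_p^{2n}$, acting by scaling,
the first sentence follows.

Conjugation by $\iota$ is an involution of $\O(\G)/\e^2$ which is
trivial modulo $\e$ and sends $\e$ to $-\e$. Its invariants form a Hopf
algebra mapping isomorphically to $\O(\G_k)$. \eop

\st{Lemma 2.4}{The scheme $P$ of Poisson isomorphisms between $\O_X$
and $S_k\otimes\O_{X'}$ is a $G_0$-torsor over $X'$, and $P$ is smooth
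over $k$.}

\pf Identify a fiber of $X\to X'$ with the spectrum of
$S_k=k[u_1,\ldots,u_{2n}]/(u_i^p)$ in such a way that $\sigma$ and
$\sigma_0$ agree at the origin. Both are fixed by the Cartier operator,
so they have the same de Rham class on $S_k$. Give $u_i$ and $du_i$
weight one. Then $\sigma-\sigma_0=d\beta$, where all terms of $\beta$
have weight at least $j$, for some $j\geq3$. Let $\xi$ be the vector
field corresponding to $\beta$ under $\sigma_0$. The automorphism
$u_i\mapsto u_i-\xi(u_i)$ preserves de Rham classes and raises $j$. By
induction, $\sigma$ is equivalent to $\sigma_0$.

Evaluation at the origin defines $P\to X$. Local coordinates give a
morphism from an open subset of $X$ to the space of 2-forms on $S_k$.
Since $X$ is reduced, it factors through the orbit of $\sigma_0$ under
the smooth group of automorphisms of $S_k$ fixing the origin. So
$P\to X$ is an $H$-torsor. Thus $P$ is smooth, and faithfully flat over
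$X'$. \eop

As $X'$ is simply connected, $P$ reduces to a $\G_k$-torsor. By Lemma
2.4, the resulting morphism $X'\to B\G_k$ is smooth. Its relative
tangent sheaf consists of the invariant vector fields on the torsor.
These act faithfully on $\O_X$ by Poisson derivations. Every Poisson
derivation is $\O_{X'}$-linear and so arises in this way. Hence the
relative tangent sheaf is the locally free $\O_{X'}$-module ${\cal P}$
of Poisson derivations of $\O_X$.

A {\it lifting} over an affine open set $U\subset X'$ is a flat
deformation of $U\to B\G_k$ over $R/\e^j$, or formally over $R$. It
gives a deformation $Z$ of $\O(U)$ and a $Z$-algebra $A$, which is a
form of $S\otimes Z$ with $A/\e=\O_X(U)$. By the deformation theory of
smooth representable morphisms [Ol], liftings and isomorphisms of
liftings extend to all orders. The automorphisms modulo $\e^{j+1}$
which are trivial modulo $\e^j$ are the $1+\e^j\xi$ with
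$\xi\in{\cal P}(U)$. We only use sets $U$ for which $\O(U)$ is generated
by units.

\st{Lemma 2.5}{For a formal lifting, there is a canonical homomorphism
$\nu:A^\times\to Z^\times$ with $\nu(u)\equiv u^p\bmod\e^2$. For
$j\geq2$ it maps $1+\e^jA$ into $1+\e^{j+p-1}Z$. An automorphism
congruent to $1+\e^j\xi$ modulo $\e^{j+1}$, $j\geq2$, acts on $Z$ as
$1+p\e^j\delta(\xi)$ modulo $\e^{j+p}$, where
$$0\longrightarrow\O_X/\O_{X'}\longrightarrow{\cal P}
\stackrel{\delta}{\longrightarrow}T_{X'}\longrightarrow0$$
is exact.}

\pf The reduced trace divided by $p^n$ is a projection $\tau:A\to Z$.
On $S$ it extracts the coefficient of the monomial $1$. The $p$-th
power of a monomial is central, so Jacobson's formula shows that
$u^p\equiv z\bmod\e^2$ for some $z\in Z^\times$. Put
$$\nu(u)=z\exp\tau\log(z^{-1}u^p).$$
The series converge, since $\e^2$ has valuation greater than
$1/(p-1)$. We have
$$\nu(u)\equiv u^p\bmod\e^2,\qquad\nu(u)^{p^n}={\rm Nrd}(u)^p.$$
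These properties determine $\nu(u)$, because $1+\e^2Z$ is torsion-free.
Reordering $(uv)^p$ takes $\binom p2$ transpositions, so
$(uv)^p\equiv u^pv^p\bmod\e^2$. Therefore $\nu$ is a homomorphism,
compatible with isomorphisms. For $j\geq2$,
$$\nu(1+\e^ja)=\exp\bigl(p\,\tau\log(1+\e^ja)\bigr)\equiv
1+p\e^j\tau(a)\bmod\e^{j+p}.$$

The elements $\nu(u)$ generate $Z$ topologically, and
$g\nu(u)=\nu(u)\nu(u^{-1}gu)$ for an automorphism $g$. This gives the
asserted action on $Z$, with $\delta(\xi)(u^p)=u^p\tau(\xi(u)/u)$.
Exactness is checked on fibers. Taking for $u$ lifts of the $x_i$, we
see that $\delta$ sends the derivation (2.2) to $(c_1,\ldots,c_{2n})$.
\eop

{\it Proof of Proposition 2.1}. Choose formal liftings on an affine
cover, isomorphisms $g_{\alpha\beta}$ on the overlaps, and units
$u_{\alpha\beta}\in A_\alpha$ lifting the transition functions of $L$.
We modify these data successively so that
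$$g_{\alpha\beta}g_{\beta\gamma}\equiv g_{\alpha\gamma},\qquad
u_{\alpha\beta}\,g_{\alpha\beta}(u_{\beta\gamma})\equiv
u_{\alpha\gamma}\pmod{\e^j}.$$
Suppose this holds for some $j\geq1$. The obstruction to the first
congruence for $j+1$ is a class $o\in H^2({\cal P})$. For $j=1$ it
vanishes by Lemma 2.3. For $j\geq2$, Lemma 2.5 shows that the
$g_{\alpha\beta}|_Z$ and the $\nu(u_{\alpha\beta})$ define a deformation
of $(X',L)$ over $R/\e^{j+p-1}$. Up to a unit, $\delta(o)$ is the
obstruction to extending this deformation of $X'$ one step further. It
vanishes because ${\cal H}$ is smooth. By (2.1), $o=0$.

Having corrected the $g_{\alpha\beta}$, we find an obstruction to the
second congruence in $H^2(\O_X)$. We may still change the
$g_{\alpha\beta}$ at order $\e^j$ by a constant multiple of the cocycle
$\{u_{\alpha\beta},\cdot\}/u_{\alpha\beta}$. This changes the
obstruction by a corresponding multiple of the contraction of
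$c_1(L)^2$ with $\sigma^{-1}$, which spans $H^2(\O_X)$. So this
obstruction can be removed as well.

In the limit, Grothendieck's existence theorem gives a projective
lifting ${\cal Z}$ of $(X',L)$ over $R$. It carries a locally free
algebra $\A$ which reduces to $\O_X$ and is Azumaya on the generic
fiber. Choose an embedding $R\subset\C$ over $F$. Then ${\cal Z}_\C$ is
a point of ${\cal H}$, so it lies in our deformation class. After any
finite extension of $R$, the reduction of $\A$ at the generic point of
the special fiber is the field $k(X)$. Hence $\A$ has no zero divisors
there, and it is generically a division algebra on ${\cal Z}_\C$.

Specialization and the Riemann--Roch theorem for Frobenius give
$$\kappa\,\kappa^\vee\td=\ch(\A)\td=p^{2n}\td(1/p).$$
It remains to prove $\kappa=\kappa^\vee$. Put $r=p^n$, and consider the
antisymmetrizing idempotent of $S[1/p]^{\otimes r}$. Intersect with
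$S^{\otimes r}$ the left ideal and the right ideal which it generates.
The two resulting direct summands are stable under $\G$. They are
interchanged by $\iota$, so they agree modulo $\e$. The associated
bundles on ${\cal Z}$ therefore have the same Chern character. On
${\cal Z}_\C$ these characters are $\kappa^r$ and $(\kappa^\vee)^r$.
\eop

\section{Manifolds with two Lagrangian fibrations}

From now on $X$ is as in Theorem 1.2 and $p_0$ is a good prime. All
but finitely many primes are good.

\st{Proposition 3.1}{Some projective deformation $M$ of $X$ has two
Lagrangian fibrations $f,f':M\to\P_n$ such that $\ell=f^*\O(1)$ and
$\theta=f'^*\O(1)$ are primitive and form a basis of
${\rm Pic}(M)_\Q$, and $\int\ell^n\theta^n$ is prime to $p_0$. The class
$\ell+\theta$ is ample. The inverse image of a prime divisor under $f$
or $f'$ is integral.}

\pf By [AV], there is a constant $C_0$ such that the walls of the
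K\"ahler cone of any deformation of $X$ are orthogonal to integral
$(1,1)$-classes $x$ with $-C_0\leq q(x)<0$.

Since $q$ has rank at least 3 modulo $p_0$, the lattice
$H^2(X,\Z_{p_0})$ contains a unimodular hyperbolic plane. Fix an
integral class $a$ with $q(a)>0$ which pairs to a unit with an
isotropic vector of this plane. By Meyer's theorem and weak
approximation, there are infinitely many primitive isotropic $\ell$
with $p_0\nmid q(a,\ell)$. We may take them so that the planes
$\langle a,\ell\rangle$ stay in a compact family of real hyperbolic
planes.

Suppose such a plane contains an integral $x$ with $-C_0\leq q(x)<0$.
Then $q(a,x)^2-q(a)q(x)$ is a square, which bounds $q(a,x)$. So $x$ lies
in a bounded set, and only finitely many planes are affected. Take one
of the others. It is unimodular at $p_0$, so its two primitive
isotropic vectors pair to a $p_0$-adic unit.

By the surjectivity of the period map and $b_2\geq5$, this plane is
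${\rm Pic}(M)_\Q$ for some deformation $M$, which is projective. The nef
cone of $M$ is the closure of the positive cone. Theorem 1.1 gives $f$
and $f'$, and the Fujiki relation shows that $\int\ell^n\theta^n$ is
prime to $p_0$.

A component of the inverse image of a prime divisor under $f$ is
orthogonal to $\ell$, hence proportional to $\ell$. As the fibers are
connected, it is the whole inverse image. The latter is reduced by
Theorem 1.1. \eop

Fix such an $M$, and write $B$ for the base of $f$. Put
$$\chi_0=\frac1{n!}\int\ell^n\theta^n,\qquad N=2\chi_0.$$
Thus $\chi_0$ is the Euler characteristic of $\theta$ on a fiber of $f$.

\st{Proposition 3.2}{There is an infinite set $I$ of positive integers
$m$ such that $p=Nm+1$ is prime and $M$ carries a vector bundle $V_m$
with
$$v(V_m)=p^ne^{\mu}\sqrt{\td}(1/p),\qquad\mu\in\frac mp\theta+\Q\ell,$$
whose restriction to a general fiber of $f$ is simple and
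semihomogeneous.}

\pf Take $\A$ as in Proposition 2.1, with $p$ large. Since $H^3(\Z)$
has no $p$-torsion, $\A={\rm End}(E)$ for a topological vector bundle
$E$. Write
$$\Pi_p(q(x))=\int e^x\sqrt{\td}\cdot\sqrt{\td}(p).$$
The index theorem gives $\Pi_p(q(x))\in p^n\Z$ for every
$x\in p\mu(E)+pH^2(\Z)$. Modulo $p$, $\Pi_p$ is the fixed polynomial
given by $\int e^x\sqrt{\td}$. It has degree $n$, and its constant term
is nonzero by [HiSa]. Hence each such $q(x)$ is $p$-integral and
reduces to one of at most $n$ nonzero residues.

Apply this to $q(x+py)=q(x)+2p\,q(x,y)+p^2q(y)$ for $y\in H^2(\Z)$. We
see that $p\,q(x,y)$ is $p$-integral and, replacing $y$ by its
multiples, that it is divisible by $p$. As $p$ is large, $q$ is
unimodular at $p$. So $\alpha=p\mu(E)$ is integral and
$q(\alpha)\not\equiv0\bmod p$.

Choose $\beta=m\theta+b\ell$ with $q(\beta)\equiv q(\alpha)\bmod p$. The
monodromy group has finite index in ${\rm O}(q)$ by [BL, Theorem 1.1].
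By strong approximation, for large $p$ some parallel transport to $M$
sends $\alpha$ to $\beta$ modulo $p$.

We now use two results of Verbitsky ([Ve1], [Ve2]; see [Mk1] for the
twisted case). First, a stable projective bundle whose $\kappa_2$ is a
multiple of $c_2$ extends along the twistor line of the K\"ahler class,
and remains stable. Second, any parallel transport is realized by a
chain of twistor lines meeting at manifolds with trivial Picard group.
The first and last lines may be given by any K\"ahler classes
orthogonal to no nonzero integral $(1,1)$-class. At the junctions,
stability does not depend on the K\"ahler class.

Our $\A$ is stable for every K\"ahler class, being generically a
division algebra. So it can be transported to $M$, where it is stable
for $\theta+t\ell$ with $t$ any prescribed positive irrational number.
Its class in $H^2(M,\mu_{p^n})$ is the reduction of $p^{n-1}\beta$.
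Hence it is ${\rm End}(V_m)$ for a vector bundle with
$\mu(V_m)=\beta/p$.

For large $t$, $V_m$ is semistable on the general fiber (cf.\ [OG]).
Otherwise it is strictly semistable for $\theta+t'\ell$ with some
$t'>t$. The difference $\lambda$ of the classes $\mu$ of a destabilizing
subsheaf and quotient is $a(\theta-t'\ell)$, with $|a|$ bounded below
in terms of the rank. Bogomolov's inequality for the subsheaf and the
quotient, with the Fujiki relations, bounds
$-q(\lambda)=2a^2t'q(\theta,\ell)$ in terms of the rank and $\kappa_2$.
This bounds $t'$.

On a general fiber $\kappa_2(V_m)=0$. By [Na, IV.4.1], the restriction
is an iterated extension of stable projectively flat bundles with
$\mu=(m/p)\theta$. Such a bundle of rank $r$ has Euler characteristic
$r(m/p)^n\chi_0$, so $p^n$ divides $r$. Thus the restriction is itself
stable and projectively flat, hence simple and semihomogeneous. \eop

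\section{Results on sheaves on Lagrangian fibrations}

Coordinates on a small ball $U\subset B$ give commuting Hamiltonian
vector fields $\xi_1,\ldots,\xi_n$. They integrate to an action
$v\mapsto t_v$ of $\C^n$ on $f^{-1}(U)$ (cf.\ [Hw, Proposition 3.3]).
Put $L_v=t_v^*\theta\otimes\theta^{-1}$. The action on the locally free
sheaf $R^1f_*\O$ is trivial. Hence each $L_v$ is invariant and
$v\mapsto L_v$ is a homomorphism.

For $s\in\Q$, call a coherent sheaf $\F$ on a fiber $M_b$
{\it $s$-homogeneous} if $t_v^*\F\cong\F\otimes L_{sv}$ for all $v$. Let
$d(b)$ be the minimal rank of $df$ along $M_b$, which is the minimal
dimension of an orbit. By Sard's theorem, the set where $d(b)\leq d$
has dimension at most $d$.

\st{Lemma 4.1}{Let $\F$ be an $s$-homogeneous sheaf on $M_b$.

(1) If $s>0$, then $H^i(\F)=0$ for $i>\dim{\rm Supp}\,\F-d(b)$.

(2) If $s=0$, then $H^*(\F\otimes L_v)=0$ for $v$ outside countably many
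affine subspaces of dimension at most $n-d(b)$.}

\pf We use Noetherian induction on the support. Filtering by powers of
the ideal of a component, we may assume that $\F$ is a sheaf on an
invariant integral subvariety $Y$. Let $G$ be the Zariski closure of
the image of $\C^n$ in ${\rm Aut}(Y)$, and let $\rho:\tilde Y\to Y$ be an
equivariant resolution. The kernel and cokernel of
$\F\to\rho_*\rho^*\F$ are $s$-homogeneous with smaller support. For
$j>0$, $R^j\rho_*\rho^*\F$ is $s$-homogeneous with support of dimension
at most $\dim Y-j-1$. So it suffices to treat $\rho^*\F$.

A closed $G$-orbit $O\subset\tilde Y$ is an abelian variety isogenous to
the maximal abelian quotient of $G$. It is finite over its image in
$Y$, so $\theta|_O$ is ample and $\dim O\geq d(b)$. The homomorphism
$g\mapsto g^*\theta\otimes\theta^{-1}$ maps $G$ onto an abelian
subvariety of ${\rm Pic}^0(\tilde Y)$, whose restriction map to
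${\rm Pic}^0(O)$ is an isogeny. Let $\pi:\tilde Y\to A$ be the dual
quotient of the Albanese map. Then $\pi$ is equivariant, $O\to A$ is an
isogeny, and $L_v=\pi^*L'_v$. The fibers of $\pi$ have dimension at
most $\dim Y-d(b)$.

The sheaves $E=R^j\pi_*\rho^*\F$ satisfy $t_v^*E\cong E\otimes L'_{sv}$.
By Zariski density they are semihomogeneous vector bundles, with
$\mu=s\theta$ on $O$. Now apply [Mu]. For $s>0$ they have no higher
cohomology. For $s=0$, their twists by all but finitely many elements
of ${\rm Pic}^0(A)$ have no cohomology, and $v\mapsto L'_v$ has rank at
least $d(b)$. \eop

Let $C\subset B$ be a general line. Then $M_C=f^{-1}(C)$ is smooth of
dimension $n+1$. At a general point $b$ of a divisor $D$, the image of
$df$ contains $T_b(D)$ at every point of $M_b$. So for each $b\in C$ we
may choose coordinates such that $\xi_2,\ldots,\xi_n$ are independent
along $M_b$. Call a vector bundle or a projective bundle on $M_C$
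{\it liftable} if, locally over $C$, the $\xi_i$ lift to it. The
bundles $\ell$ and $T(M)|_{M_C}$ are liftable. The next lemma is a form
of Bott's vanishing theorem.

\st{Lemma 4.2}{Every monomial of degree at least 3 in the Chern classes
of liftable vector bundles vanishes in $H^*(M_C,\Q)$.}

\pf Take small discs around the critical values in $C$. Using a
partition of unity on $C$, choose connections of type $(1,0)$ which
agree with the liftings along $\xi_2,\ldots,\xi_n$ over these discs,
and are holomorphic along each fiber elsewhere. Over the discs, the
$(1,1)$-part of the curvature is annihilated by $\xi_2,\ldots,\xi_n$.
Elsewhere it lies in the ideal generated by $dt$ and $d\bar t$, for a
coordinate $t$ on $C$. In both cases a product of three entries
vanishes. So the monomial vanishes in Dolbeault cohomology, which is
enough because $M_C$ is K\"ahler. \eop

For a vector bundle $E$ of rank $r$ on $M_C$ with
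$\mu(E)=s\theta+b\ell$, put
$$e(E)=\frac1{(n-1)!\,\chi_0}\int_{M_C}
\Bigl(\frac{\kappa_2(E)}r+\frac{c_2(M)}{24}\Bigr)\theta^{n-1}.$$
Put $\langle E,E'\rangle=\int_{M_C}\ch(E)^\vee\ch(E')\td(M)$. This
differs from $\chi(E,E')$ by a fixed multiple of the Euler pairing on a
fiber. So it is preserved by $C$-linear autoequivalences of $D^b(M_C)$.

Suppose that $\P E$ and $\P E'$ are liftable. Apply Lemma 4.2 to
$E^{\otimes r}\otimes(\det E)^{-1}$ and its analog for $E'$. Since
$\theta^{n+1}=0$ and $\ell^2=0$ on $M_C$, we get
$$\langle E,E'\rangle=\chi_0\,rr'(s'-s)^{n-1}
\bigl[(s'-s)(b'-b)+e(E)+e(E')\bigr].\eqno(4.1)$$

\section{Extension of a Fourier--Mukai kernel}

The generic fiber $M_\eta$ of $f$ is a torsor under an abelian variety
$J$. Let $\phi:J\to J^\vee$ be the polarization defined by $\theta$. Then
$N\phi^{-1}$ is twice a polarization of $J^\vee$, so it comes from a
symmetric ample line bundle defined over $\C(B)$. Let ${\cal U}$ be the
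dual of the Fourier--Mukai transform of this line bundle. Let $K_\eta$
be the pull-back of ${\cal U}$ to $M_\eta\times M_\eta$ under
$(y,x)\mapsto x-y$.

We recall the standard properties of ${\cal U}$ (see [Mu]). It is
symmetric, simple, semihomogeneous and Gieseker stable. It has rank
$N^n/\chi_0$, $\mu=\theta/N$ and Hilbert polynomial $(Nm+1)^n$. Its
translates are pairwise non-isomorphic. For $m>0$, its convolution
with $\theta^m$ is simple and semihomogeneous, of rank $(Nm+1)^n$, with
$$\mu=s_m\theta,\qquad s_m=\frac m{Nm+1}.$$

\st{Proposition 5.1}{$K_\eta$ extends to a coherent sheaf $K$ on
$M\times_BM$ which is the kernel of an autoequivalence of $D^b(M)$.}

We start in codimension one.

\st{Lemma 5.2}{There is an open set $B_1\subset B$, with complement of
codimension at least 2 and inverse image $M_1$, such that $K_\eta$
extends to a Cohen--Macaulay sheaf $K_1$ on $M_1\times_{B_1}M_1$ with the
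following properties.

(1) It is flat over both factors, and over a general line $C$ it
defines an autoequivalence of $D^b(M_C)$.

(2) Up to line bundles pulled back from the first factor,
$(1\times t_v)^*K_1\cong K_1\otimes{\rm pr}_2^*L_{v/N}$ and
$(t_v\times t_v)^*K_1\cong K_1$.}

\pf Consider the relative moduli space of semistable sheaves on the
fibers of $f$ with Hilbert polynomial $(Nm+1)^n$. The constant term is
1, so these sheaves are stable and the moduli space is fine [HL,
Section 4.6]. Let $Y$ be the closure of the image of $M_\eta$ under the
map defined by $K_\eta$. It is projective over $B$ and birational to $M$.
Write $K_y$ for the sheaf corresponding to $y\in Y$. Locally over $B$,
the operations $t_v^*$ and $\otimes L_{v/N}$ act on $Y$. They agree on a
dense open set, hence everywhere.

For $y,y'\in Y_b$, the sheaves ${\cal E}xt^i(K_y,K_{y'})$ are therefore
$0$-homogeneous. Let $\Gamma_y\subset Y_b$ be the set of $y'$ with
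${\rm Ext}^*(K_y,K_{y'})\neq0$. Consider its inverse image under the
action map $\C^n\times Y_b\to Y_b$. By Lemma 4.1 (2), this inverse image
projects to $Y_b$ with fibers of dimension at most $n-d(b)$. When
$\dim Y_b=n$, it follows that
$$\dim\Gamma_y\leq n-d(b).\eqno(5.1)$$

We apply [BM, Theorem 6.1]. It concerns an irreducible component of a
fine projective moduli space of stable sheaves on a smooth projective
variety. Assume that both have the same dimension $j$, that the sheaves
are invariant under the canonical bundle, and that the pairs with
nonzero ${\rm Ext}^*$ form a set of dimension at most $j+1$. Then the
component is smooth and the universal sheaf defines an equivalence.

The variety $Y_C$ is integral of dimension $n+1$. It is such a
component for $M_C$, because ${\rm Ext}^1(K_y,K_y)$ has dimension $n+1$
for general $y$. By (5.1), the set of pairs has dimension at most
$n+1$. So $Y_C$ is smooth and $D^b(Y_C)\cong D^b(M_C)$. Comparing Serre
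functors, we see that the canonical bundle of $Y_C$ is pulled back from
$C$.

Over a suitable $B_1$, the varieties $Y$ and $M$ are thus birational
smooth relative minimal models. So they are isomorphic in codimension
one. A relatively ample divisor on $Y$ becomes a divisor on $M_1$ which
is ample on the generic fiber. It is relatively ample because
${\rm Pic}(M)$ has rank 2. Hence $Y\cong M$ over $B_1$. Let $K_1$ be the
universal sheaf, normalized so as to extend $K_\eta$. Then (2) holds
because the two sides have the same classifying map.

We may assume that $d(b)\geq n-1$ on $B_1$. The locus where the pure
sheaf $K_y$ is not Cohen--Macaulay is invariant and has dimension at
most $n-2$, so it is empty. Thus $K_1$ is Cohen--Macaulay, and
consequently flat over both factors. \eop

For large $m$, the sheaf
$W_m={\rm pr}_{1*}(K_1\otimes{\rm pr}_2^*\theta^m)$ is a vector bundle on
$M_1$, and the higher direct images vanish. The transpose of the kernel
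of an equivalence is again one. So by Lemma 5.2 the natural map
$$Rf_*\theta^{m'-m}\longrightarrow Rf_*{\cal H}om(W_m,W_{m'})
\eqno(5.2)$$
is an isomorphism over a general line, hence in codimension one.

Take $m'=m$. The traceless endomorphisms of $W_m$ then have no direct
images over $C$. Hence $W_m|_{M_b}$ is simple for $b\in C$, and $\P W_m$
is liftable. Integrating the lifted vector fields and comparing
determinants, we see that $W_m|_{M_b}$ is $s_m$-homogeneous.

\st{Lemma 5.3}{$e(W_m)=e(\O)/(Nm+1)^2$.}

\pf Write $\mu(W_m)=s_m\theta+b_m\ell$ and $e_m=e(W_m)$. These are
rational functions of $m$, because $\ch(W_m)$ is a polynomial in $m$. We
have $\langle W_m,W_{m'}\rangle=\langle\theta^m,\theta^{m'}\rangle$. By
(4.1), for $m\neq m'$ this reads
$$(m'-m)(b_{m'}-b_m)+(Nm+1)(Nm'+1)(e_m+e_{m'})=2e(\O).$$
This is an identity of rational functions. Put $m'=m$. \eop

Fix a large $m$ and write $W=W_m$. For a sheaf $Q$ supported on
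finitely many fibers of $M_C$, put
$$\deg Q=\int_{M_C}\bigl[\ch(Q)e^{-s_m\theta}\bigr]_2\,\theta^{n-1}.$$
Then $\deg(W|_{M_b})=0$. Slope stability of $W|_{M_b}$ means that every
proper quotient of dimension $n$ has positive degree. If $E\subset W$
is a locally free subsheaf with quotient of this kind, then
$$e(W)-e(E)=\frac{\deg(W/E)}{(n-1)!\,\chi_0\,{\rm rk}\,W}.\eqno(5.3)$$

\st{Lemma 5.4}{Let $D\subset B$ be a prime divisor. Then $W|_{M_b}$ is
slope stable for very general $b\in D$.}

\pf Suppose not. The sheaf $W|_{M_b}$ is simple and Cohen--Macaulay, so
it is not polystable either. Its Harder--Narasimhan filtration, or its
socle if it is semistable, gives a canonical proper pure quotient
$Q_b\neq0$ with $\deg Q_b\leq0$ (cf.\ [HL, Sections 1.5 and 1.6]). Being
canonical, $Q_b$ is $s_m$-homogeneous and is defined over $\C(D)$.

Take $C$ very general, and let $E$ be the kernel of
$W|_{M_C}\to\bigoplus_{b\in C\cap D}Q_b$. It is reflexive and is
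preserved by the lifted flows. The locus where it is not locally free
is invariant and has dimension at most $n-2$, so it is empty. Thus $E$
is a vector bundle and $\P E$ is liftable. As $f^{-1}(D)$ is integral,
$\mu(E)=s_m\theta+b'\ell$ with $b'<b_m$. By (5.3), $e(E)\geq e(W)$.

Put $W'=W_{m+1}$. Formula (4.1) gives
$$0<\langle E,W'\rangle-\langle W,W'\rangle
=\sum_{b\in C\cap D}\chi\bigl({\cal H}om(Q_b,W'|_{M_b})\bigr).$$
The sheaves on the right are $(s_{m+1}-s_m)$-homogeneous. By Lemma 4.1
(1) they have no cohomology in degrees above one, so one of them has a
nonzero section. Consequently, over the generic point of $D$, there is
a nonzero map $W\to W'$ which is not injective.

By (5.2), this map is induced by multiplication on $K_1$ by a nonzero
section of $\theta$ on the generic fiber of $f^{-1}(D)\to D$. That fiber
is integral and $K_1$ is flat over the second factor. So the map is
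injective, a contradiction. \eop

\st{Lemma 5.5}{For large $m\in I$, $W_m$ is the restriction to $M_1$ of
a twist of $V_m$ by a power of $\ell$.}

\pf Put $p=Nm+1$. By [Mu, Section 7], on the geometric generic fiber
$V_m\cong W_m\otimes L$ for some $L\in J^\vee$, unique modulo
$J^\vee[p]$. Since ${\rm Pic}(M_\eta)={\rm Pic}(M)/\Z\ell\cong\Z$, the
determinants agree, so the order of $L$ is a power of $p$. For the same
reason, $J^\vee(\C(B))$ is killed by the degree of a closed point of
$M_\eta$. The point $L^p$ is rational over $\C(B)$, so it is trivial for
large $p$. The bundles being simple, we get $V_m\cong W_m$ on $M_\eta$.

Twist $V_m$ so that it is a subsheaf of $W=W_m$. Proposition 3.2 and
Lemma 5.3 give $e(V_m)=e(W)$. So $\deg(W/V_m)=0$ over a very general
line, by (5.3). If $t$ is a local coordinate at $b\in C$, then $W/V_m$
is filtered near $M_b$ with graded pieces
$$(V_m+t^jW)/(V_m+t^{j+1}W).$$
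These are quotients of $W|_{M_b}$. By Lemma 5.4 they have non-negative
degree, hence degree zero. So each of them either is $W|_{M_b}$ or has
dimension less than $n$. It follows that $V_m$ agrees in codimension one
with the twist of $W$ by the pull-back of a divisor. Both sheaves are
locally free, so they agree. \eop

{\it Proof of Proposition 5.1}. Let $K$ be the direct image of $K_1$ on
$M\times_BM$. It is coherent, since the complement has codimension at
least 2. The sheaf ${\rm pr}_{1*}(K\otimes{\rm pr}_2^*\theta^m)$ is the
reflexive extension of $W_m$. By Lemma 5.5 it is locally free for
infinitely many $m$. Hence the fibers $K_y$ have constant Hilbert
polynomial, and $K$ is flat over the first factor.

Lemmas 5.3--5.5 used only Lemma 5.2 (1) and the form of $K_\eta$, which
are symmetric in the two factors. So $K$ is also flat over the second
factor. Moreover, the functor $\Phi$ with kernel $K$ and
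$\Phi(\O_y)=K_y$ sends $\theta^m$ to a twist of $V_m$ for large $m\in I$.

The isomorphisms of Lemma 5.2 (2) extend to $K$. Indeed, $K$ has depth
at least 2 along the complement. So the direct images, on the first
factor, of the relevant sheaves of homomorphisms are reflexive of rank
one, hence invertible, and the evaluation maps are isomorphisms.
Therefore (5.1) holds for every $b\in B$, with ${\rm Ext}$ taken on $M$.
The pairs $(y,y')$ with ${\rm Ext}^*(K_y,K_{y'})\neq0$ thus form a set of
dimension at most $2n$.

Let $\Phi^L$ be the left adjoint of $\Phi$. The kernel ${\cal Q}$ of
$\Phi^L\Phi$ is locally a complex of vector bundles in degrees
$[-2n,0]$ on $M\times M$, and its support has codimension at least $2n$.
By the acyclicity lemma it is a sheaf, as in [Ar]. The counit
${\cal Q}\to\O_\Delta$ is surjective because $K_y\neq0$. To see that it is
injective, it suffices to prove
$$\chi(\Phi\theta^m,\Phi\theta^{m'}\otimes\ell^j)=
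\chi(\theta^m,\theta^{m'}\otimes\ell^j)\eqno(5.4)$$
for all $j$ and all large $m\neq m'$ in $I$. For then ${\cal Q}$ and
$\O_\Delta$ have the same Hilbert polynomial on $M\times_BM$.

Write $\widetilde H=\Q\alpha\oplus H^2\oplus\Q\beta$, with $\alpha,\beta$
isotropic of degrees $-2,2$ and $(\alpha,\beta)=-1$. The structure sheaf
is atomic [Be2]. This means that $v(\O)$ has the same stabilizer in $\g$
as a vector $\tilde v\in\alpha+\Q\beta$. So for $g,g'\in{\bf G}$ the Mukai
pairing of $gv(\O)$ and $g'v(\O)$ is a fixed polynomial in
$(g\tilde v,g'\tilde v)$.

Let $w\in\g$ be the grading operator, equal to $i-2n$ on $H^i$.
Proposition 3.2 says that $v(V_m)=e^\mu p^{-w/2}v(\O)$. For each side of
(5.4), the corresponding inner product in $\widetilde H$ is
$$-(m'-m)\,q(\theta,\ell)\,j+\mbox{constant}.$$
Thus the two sides are polynomials of degree $n$ in $j$ which differ by
a translation of the variable. Their two leading coefficients agree,
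because (5.2) for the transposed kernel is an isomorphism in
codimension one. So the translation is zero, and (5.4) holds.

Hence $\Phi$ is fully faithful. It is an equivalence since the
canonical bundle of $M$ is trivial. \eop

\section{Use of the pair of fibrations}

Both theorems are invariant under deformation, so we may take $X=M$.
Write $p=p_0$ again. Apply Proposition 5.1 to $f$ and to $f'$, and let
$\Theta$ be the composite of the two autoequivalences. General fibers
of $f$ and $f'$ meet transversally in $n!\chi_0$ points. So the kernel
${\cal E}$ of $\Theta$ has rank
$$r=(N^n/\chi_0)^2\,n!\,\chi_0,$$
which is prime to $p$ by Proposition 3.1. Write
$c_1({\cal E})/r={\rm pr}_1^*a+{\rm pr}_2^*a'$, the first factor being the
source, and put
$$T=e^{-a'}\circ\Theta^H\circ e^{-a}\in{\rm GL}(H^*(M,\Q)).$$
Let $\g=\g_{-2}\oplus\g_0\oplus\g_2$ be the decomposition by degree. Then
$\g_2$ consists of the cup products $e_x$ with classes $x\in H^2$. Let
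${\rm pt}$ be the class of a point.

\st{Lemma 6.1}{$T$ is an automorphism of $H^*_{(p)}$. It satisfies
$T({\rm pt})=T^{-1}({\rm pt})=r\cdot1$ and $T^{-1}\g_2T=\g_{-2}$.}

\pf Since $p>2n$, the Chern character identifies the topological
$K$-theory of $M$, localized at $p$ and taken modulo torsion, with
$H^*_{(p)}$. The class $\td$ is $p$-integral: this holds for the
universal polynomials below the top degree, and
$\td_{2n}=(n+1){\rm pt}$. Hence $\sqrt{\td}$, $e^a$ and $e^{a'}$ are units
of the ring $H^*_{(p)}$. The equivalence $\Theta$ acts on topological
$K$-theory compatibly with Mukai vectors [AT, Section 2]. This proves
the first assertion.

The rest follows an argument of Markman [Mk2]. By [Ta, Theorem A], a
derived equivalence normalizes $\g$, hence so does $T$. The lines
spanned by ${\rm pt}$ and $1$ lie in the irreducible submodule $SH$
generated by $1$, which occurs once in $H^*$. Their stabilizers are the
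opposite parabolic subalgebras $\g_0\oplus\g_{\pm2}$.

By the definition of $T$, the class $T({\rm pt})$ has component $r$ in
$H^0$ and zero in $H^2$. It generates an irreducible submodule with
nonzero projection to $H^0$, which must be $SH$. The line through it is
stabilized by a parabolic subalgebra, so it lies in the closed orbit in
$\P(SH)$. The points of this orbit with nonzero component in $H^0$ are
the classes $e^x$, $x\in H^2$. Hence $T({\rm pt})=r\cdot1$.

The inverse of $\Theta$ has kernel ${\cal E}^\vee[2n]$, so the same
argument applies to $T^{-1}$. Therefore $T$ interchanges the two
parabolic subalgebras, and hence their nilradicals. \eop

{\it Proof of Theorem 1.2}. There is a linear isomorphism
$y\mapsto\Lambda_y$ from $H^2(M,\Q)$ to $\g_{-2}$ with
$[e_y,\Lambda_y]=q(y)w$. For $q(y)\neq0$, the dual Lefschetz operator of
$y$ is $\Lambda_y/q(y)$. The commutation relations of
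${\mathfrak{so}}(\widetilde H)$ give, for $x,y\in H^2$,
$$\Lambda_y(x)=2n\,q(x,y),\qquad
\Lambda_y(x^2)=4(n-1)\,q(x,y)\,x+2q(x)\,y,\eqno(6.1)$$
$$\Lambda_y^{2n}({\rm pt})=\frac{((2n)!)^2}c\,q(y)^n.\eqno(6.2)$$

By Lemma 6.1, there is a linear automorphism $\psi$ of $H^2(M,\Q)$ with
$T^{-1}e_yT=\Lambda_{\psi(y)}$. For $y\in H^2_{(p)}$, this operator
preserves $H^*_{(p)}$. Apply (6.1) to $\psi(y)$, with an integral class
$x$ such that $p\nmid q(x)$. We obtain
$\psi(H^2_{(p)})\subset H^2_{(p)}$.

On the other hand, $T^{-1}e_y^{2n}T({\rm pt})=r^2c\,q(y)^n$. Comparing
with (6.2), we find
$$q(\psi(y))^n=\Bigl(\frac{rc}{(2n)!}\Bigr)^2q(y)^n.$$
So $\psi$ multiplies $q$ by a $p$-adic unit, and $\det\psi$ is a $p$-adic
unit. Therefore $\psi(H^2_{(p)})=H^2_{(p)}$. It follows that $\Lambda_y$
preserves $H^*_{(p)}$ for every $y\in H^2_{(p)}$.

Now let $p\nmid\int h^{2n}$. Then $q(h)$ is a unit, so the dual Lefschetz
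operator $\Lambda=\Lambda_h/q(h)$ preserves $H^*_{(p)}$. By the
representation theory of ${\mathfrak{sl}}_2$, the eigenvalues of
$\Lambda^je_h^j$ on $H^{2n-j}$ are products of integers between 1 and
$2n$. Hence its determinant is a $p$-adic unit. The lattices
$H^{2n\pm j}_{(p)}$ have the same rank, so $e_h^j$ is bijective.

In particular, by Poincar\'e duality the form
$$\int xy\,h^{2n-2}=\frac{c\,q(h)^{n-2}}{2n-1}
\bigl(q(h)q(x,y)+2(n-1)q(x,h)q(y,h)\bigr)$$
is unimodular on $H^2_{(p)}$. Its determinant is a unit times the
discriminant of $q$. \eop

{\it Proof of Theorem 1.3}. Let $\Gamma={\rm DMon}(M)\cap{\bf G}(\Z)$.
Every integral class of positive square is the class of a line bundle
on some projective deformation, and such classes generate $H^2(M,\Z)$.
So $\Gamma$ contains the operators $e^x$ for all $x\in H^2(M,\Z)$. They
form a lattice in the unipotent radical of a parabolic subgroup of
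${\bf G}({\bf R})$.

The group $\Gamma$ also contains their conjugates by $\Theta^H$. By Lemma
6.1, these form a lattice in the unipotent radical of an opposite
parabolic subgroup. Hence $\Gamma$ is Zariski dense in ${\bf G}$.

The Lie algebra $\g_{\bf R}={\mathfrak{so}}(4,b_2-2)$ is simple of real
rank at least 3. In a simple real algebraic group of real rank at least
2, a discrete Zariski dense subgroup which contains a lattice in the
unipotent radical of a proper parabolic subgroup is itself a lattice
[BeMi]. So $\Gamma$ has finite index in the discrete group
${\bf G}(\Z)$. \eop

\bigskip
{\bf References}

\medskip
{\small

[AT] Addington, N. and Thomas, R.: Hodge theory and derived categories
of cubic fourfolds. Duke Math. J. {\bf 163} (2014)

[AV] Amerik, E. and Verbitsky, M.: Collections of orbits of hyperplane
type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler
geometry. Int. Math. Res. Not. (2020)

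[Ar] Arinkin, D.: Autoduality of compactified Jacobians for curves with
plane singularities. J. Algebraic Geom. {\bf 22} (2013)

[Ba] Bai, D. Z.: Arinkin's sheaf and Hilbert schemes. arXiv:2611.26699

[BL] Bakker, B. and Lehn, C.: The global moduli theory of symplectic
varieties. J. reine angew. Math. {\bf 790} (2022)

[Be1] Beckmann, T.: Derived categories of hyper-K\"ahler manifolds:
extended Mukai vector and integral structure. Compos. Math. {\bf 159}
(2023)

[Be2] Beckmann, T.: Atomic objects on hyper-K\"ahler manifolds.
J. Algebraic Geom. {\bf 34} (2025)

[BeMi] Benoist, Y. and Miquel, S.: Arithmeticity of discrete subgroups
containing horospherical lattices. Duke Math. J. {\bf 169} (2020)

[BK] Bezrukavnikov, R. and Kaledin, D.: Fedosov quantization in positive
characteristic. J. Amer. Math. Soc. {\bf 21} (2008)

[BV] Bogdanova, E. and Vologodsky, V.: On the Bezrukavnikov--Kaledin
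quantization of symplectic varieties in characteristic $p$.
arXiv:2011.08259

[BZ] Bogomolov, F. and Zarhin, Y.: Ordinary reduction of K3 surfaces.
Cent. Eur. J. Math. {\bf 7} (2009)

[BM] Bridgeland, T. and Maciocia, A.: Fourier--Mukai transforms for K3
and elliptic fibrations. J. Algebraic Geom. {\bf 11} (2002)

[EM] Engel, P. and Mauri, M.: Hyperk\"ahler SYZ conjecture.
arXiv:2610.12277

[HS] Hartlieb, M. and Shah, S.: Equivalences via twisted hyperholomorphic
sheaves from transverse Lagrangian fibrations. arXiv:2608.13403

[HiSa] Hitchin, N. and Sawon, J.: Curvature and characteristic numbers of
hyper-K\"ahler manifolds. Duke Math. J. {\bf 106} (2001)

[HL] Huybrechts, D. and Lehn, M.: {\it The geometry of moduli spaces of
sheaves}. Second edition. Cambridge University Press, 2010

[Hw] Hwang, J.-M.: Base manifolds for fibrations of projective
irreducible symplectic manifolds. Invent. Math. {\bf 174} (2008)

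[KV] Kamenova, L. and Verbitsky, M.: Pullbacks of hyperplane sections for
Lagrangian fibrations are primitive. Commun. Contemp. Math. {\bf 21}
(2019); Lagrangian fibrations on hyperk\"ahler manifolds have no
multiple fibers in codimension one. arXiv:2609.14804

[KK] Kapustka, G. and Kapustka, M.: Constructions of derived equivalent
hyper-K\"ahler fourfolds. preprint

[KOS] Kim, Y.-J., Oguiso, K. and Shinder, E.: Obstructions for
codimension one multiple fibers of Lagrangian and Calabi--Yau
fibrations. arXiv:2608.10102

[Li] Liu, Z.: Smoothness criterion for Fano orbifolds and bases of
Lagrangian fibrations. arXiv:2610.20496

[LL] Looijenga, E. and Lunts, V.: A Lie algebra attached to a projective
variety. Invent. Math. {\bf 129} (1997)

[Mk1] Markman, E.: The Beauville--Bogomolov class as a characteristic
class. J. Algebraic Geom. {\bf 29} (2020)

[Mk2] Markman, E.: Rational Hodge isometries of hyper-K\"ahler varieties
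of $K3^{[n]}$ type are algebraic. Compos. Math. {\bf 160} (2024)

[Ma1] Matsushita, D.: Equidimensionality of Lagrangian fibrations on
holomorphic symplectic manifolds. Math. Res. Lett. {\bf 7} (2000)

[Ma2] Matsushita, D.: Higher direct images of dualizing sheaves of
Lagrangian fibrations. Amer. J. Math. {\bf 127} (2005)

[Mu] Mukai, S.: Semi-homogeneous vector bundles on an abelian variety.
J. Math. Kyoto Univ. {\bf 18} (1978)

[Na] Nakayama, N.: {\it Zariski-decomposition and abundance}. MSJ Memoirs
{\bf 14}, 2004

[OG] O'Grady, K.: Modular sheaves on hyperk\"ahler varieties. Algebr.
Geom. {\bf 9} (2022)

[Ol] Olsson, M.: Deformation theory of representable morphisms of
algebraic stacks. Math. Z. {\bf 253} (2006)

[OA1] OpenAI: The strong hyperk\"ahler SYZ conjecture. preprint, 2026
(github.com/openai/math)

[OA2] OpenAI: Projective-space bases of Lagrangian fibrations. preprint,
2026 (github.com/openai/math)

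[Ta] Taelman, L.: Derived equivalences of hyperk\"ahler varieties. Geom.
Topol. {\bf 27} (2023)

[Ve1] Verbitsky, M.: Hyperholomorphic bundles over a hyper-K\"ahler
manifold. J. Algebraic Geom. {\bf 5} (1996)

[Ve2] Verbitsky, M.: Cohomology of compact hyper-K\"ahler manifolds and
its applications. Geom. Funct. Anal. {\bf 6} (1996)

[Xu] Xu, Z.: Finite covers and quotient singularities. arXiv:2612.24504

}

\end{document}
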